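\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{Theorem}{\bf Theorem}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\B{{\mathbb B}}
\def\cC{{\mathcal C}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\pr{{\mathsf p}}
\def\e{\varepsilon}
\def\bif{\textup{bif}}
\DeclareMathOperator{\PCF}{PCF}
\DeclareMathOperator{\card}{Card}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The exact rate of equidistribution]{The exact rate of equidistribution of postcritically finite polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponential rate at which postcritically finite polynomials of degree $d$ with prescribed preperiods and periods equidistribute towards the bifurcation measure. Against test functions of class $C^\alpha$ the error is exactly $d^{-(\alpha-B_d(\alpha)+o(1))m}$, where $m$ is the length of the shortest critical orbit and $B_d$ is the supremum of the integral means spectra of connected Julia sets of degree $d$. The only assumption is that $m$ tends to infinity. The proof combines an effective form of Thurston's rigidity with a covering argument in parameter space.
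\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction.}

Bifurcations in a holomorphic family of rational maps are measured by a positive closed current, introduced by DeMarco~\cite{DeM}. On the space of polynomials of degree $d$, the top power of this current gives a probability measure $\mu_\bif$, see~\cite{BB,DF}. For $d=2$ it is the harmonic measure of the Mandelbrot set. Favre and Gauthier~\cite{FG} proved that postcritically finite polynomials with prescribed combinatorics equidistribute towards $\mu_\bif$. Their theorems put restrictions on the periods and give no rate.

Our purpose is to find the exact exponential rate of this convergence, for all combinatorics and in every H\"older class. The answer is given by a classical quantity from the theory of univalent functions.

\medskip

We keep the parameterization of~\cite{FG}. For $\lambda=(c_1,\ldots,c_{d-2},a)\in\C^{d-1}$ and $c_0=0$, let
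$$P_\lambda(z):=a^d+\int_0^z\prod_{i=0}^{d-2}(\zeta-c_i)\,d\zeta~.$$
A \emph{type} $\tau$ is a list of integers $m_i>n_i\ge0$, $0\le i\le d-2$. We write $|\tau|:=\sum m_i$ and $m(\tau):=\min m_i$. Let $\PCF^*(\tau)$ be the finite set of parameters for which each $c_i$ has exact preperiod $n_i$ and exact period $m_i-n_i$, and let $\mu_\tau$ be the uniform probability measure on this set. The set is empty if $d=2$ and $n_0=1$, and we exclude this case whenever $\mu_\tau$ appears. For a signed measure $\nu$ and $\alpha>0$, put
$$\|\nu\|_{-\alpha}:=\sup\left\{|\langle\nu,\varphi\rangle|,\ \|\varphi\|_{C^\alpha}\le1\right\}~.$$

The \emph{integral means spectrum} of a univalent map $f$ on $\{|z|>1\}$ fixing $\infty$ is
$$\beta_f(t):=\limsup_{r\to1}\frac{\log I_f(r)}{-\log(r-1)}~,\quad\text{where } I_f(r):=\int_0^{2\pi}|f'(re^{i\theta})|^t\,d\theta~.$$
The \emph{universal spectrum} $B(t)$ is the supremum of $\beta_f(t)$ over all such maps. We let $B_d(t)$ be the supremum over the Riemann maps of the basins of infinity of degree $d$ polynomials with connected Julia set, and we set
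$$\gamma_d(\alpha):=\alpha-B_d(\alpha)~.$$

\begin{Theorem}\label{main}
Fix $d\ge2$ and $\alpha>0$. For any sequence of types with $m(\tau_k)\to\infty$, one has
$$\|\mu_{\tau_k}-\mu_\bif\|_{-\alpha}=d^{-(\gamma_d(\alpha)+o(1))\,m(\tau_k)}~.$$
\end{Theorem}

This is both an upper and a lower bound. The periods may be bounded or equal, the $m_i$ may be of very different sizes, and periodic critical points may be mixed with strictly preperiodic ones. The next result describes the exponent.

\begin{Theorem}\label{main2}
One has $\gamma_d(\alpha)=1$ for $\alpha\ge2$, and $\inf_d\gamma_d(\alpha)=\alpha-B(\alpha)$ for all $\alpha>0$. In particular $\gamma_d(\alpha)>\alpha/2$ for $0<\alpha<2$, and $\gamma_d(1)\ge0.54$.
\end{Theorem}

The last assertion uses the bound $B(1)\le0.46$ of Hedenmalm and Shimorin~\cite{HS}. Any better upper bound for $B$ improves it; see~\cite{BIPS} for recent work on such bounds. For $\alpha=1$ our distance is comparable to the Wasserstein distance. The best Wasserstein exponent valid in all degrees is therefore $1-B(1)$, where $B(1)$ is the constant of Carleson and Jones~\cite{CJ}.

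\medskip

For $d=2$ equidistribution is due to Levin~\cite{L}, and Favre and Rivera-Letelier~\cite{FRL} obtained the exponent $1/2$ for $\alpha=1$. In any degree, weak convergence was proved in~\cite{FG} in two cases: when all $n_i$ are positive and all periods tend to infinity, and when all $n_i$ vanish and the periods are distinct. Gauthier and Vigny~\cite{GV2} treated Misiurewicz parameters with no condition on the periods, but with combinatorial weights and without a rate.

For centers of hyperbolic components with $d-1$ distinct cycles and for $\alpha=2$, Gauthier and Vigny~\cite{GV1} and Gauthier, Okuyama and Vigny~\cite{GOV} bounded the error by $d^{-m(\tau)}$ times a power of $m(\tau)$. In that case their upper bound is more precise than ours. For $\alpha<2$ interpolation then gives the exponent $\alpha/2$, which is also the one obtained in~\cite{O} for the periodic points of a single map. Theorems~\ref{main} and~\ref{main2} show that it is never the true exponent for postcritically finite polynomials.

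\medskip

Our proof uses no arithmetic. The first difficulty is that the equations $P_\lambda^{m_i}(c_i)=P_\lambda^{n_i}(c_i)$ might be almost satisfied far away from their solutions. In Section~\ref{sec:rigid} we exclude this by a \L ojasiewicz inequality, whose exponent is subexponential in $|\tau|$ near the support of $\mu_\bif$. It is a quantitative version of Thurston's contraction principle for quadratic differentials~\cite{DH}, which also underlies the transversality results of~\cite{BE,FG,LSS}.

The second difficulty is to measure the scales at which a critical orbit depends on the parameter. In Section~\ref{sec:cover} we cover a holomorphic disk of parameters by smaller disks on which the orbit either stays bounded or escapes, and we control their radii by the pressure. The covering is built by iterated rescaling, in the spirit of Yomdin~\cite{Y}. Its first step resembles Bishop's comparison of Whitney sums and Poincar\'e series~\cite{Bi}. In Section~\ref{sec:rel} we pass from disks to algebraic curves by counting unramified components, as in~\cite{BD}. Section~\ref{sec:exact} deals with exact periods and multiplicities.

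The lower bound, in Section~\ref{sec:opt}, transfers a hyperbolic set to parameter space, an idea found in~\cite{S,BE}. The identity $\sup_dB_d=B$ belongs to the theory of fractal approximation~\cite{CJ,M}. A version for Julia sets is attributed to Binder and Jones (see the survey~\cite{BS2}), and we include a short proof without claiming novelty. A related link between the universal spectrum and the value distribution of polynomials appears in~\cite{BS1}.

We do not make the term $o(1)$ explicit, and we do not compute $B_d(\alpha)$ for $\alpha<2$.

\section{The bifurcation measure and the pressure.}

\subsection{Basics.}
We put $N:=d-1$ and use the maximum norm on $\C^k$. The letter $A$ denotes constants depending only on $d$. The letter $C$ denotes constants that may also depend on auxiliary choices, but never on the type. If $D$ is a disk, $r_D$ is its radius and $sD$ is the concentric disk of radius $sr_D$.

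Let $g_\lambda:=\lim d^{-k}\log^+|P_\lambda^k|$, $g_i(\lambda):=g_\lambda(c_i)$ and $G:=\max g_i$. These functions are continuous and psh, and $g_i$ is pluriharmonic where it is positive. The connectedness locus is $\cC_d=\{G=0\}$. We write $\cS:=\supp\mu_\bif\subset\cC_d$, and we use the following known facts.
\begin{itemize}
\item[(F1)] The $P_\lambda(c_i)$ are homogeneous of degree $d$ in $\lambda$ and vanish simultaneously only at $0$. Moreover $G=\log^+|\lambda|+O(1)$ and $\mu_\bif=(dd^cG)^N=\bigwedge_idd^cg_i$. See~\cite[\S1]{FG}.
\item[(F2)] $\cS$ is the closure of the set of Misiurewicz parameters, those for which all critical points are strictly preperiodic. See~\cite{DF}.
\item[(F3)] If some marked critical points of a holomorphic family fall transversely onto repelling cycles at a parameter, then this parameter lies in the support of the wedge product of their bifurcation currents. See~\cite{Du}.
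\end{itemize}

By (F2), no parameter in $\cS$ has an attracting cycle. Hence for each $L\ge1$ there are a bounded open neighborhood $\Omega_L$ of $\cS$ and $\rho_L\in(0,\frac12]$ with the following property: for $\lambda\in\Omega_L$, two visits of an orbit to the same disk $\overline{\D}(c_j,\rho_L)$ are more than $L$ iterates apart. In particular $a\neq0$ on $\Omega_L$.

\subsection{Critical orbit relations.}\label{sec:basicrel}
Write $z_{i,k}(\lambda):=P_\lambda^k(c_i)$. To a type $\tau$ we attach the map $F=(F_i):\C^N\to\C^N$, where $F_i:=z_{i,m_i}-z_{i,n_i}$. The top degree part of $F_i$ is a nonzero multiple of $P_\lambda(c_i)^{d^{m_i-1}}$. By (F1), $F$ is proper of degree $d^{|\tau|}$. The measure
$$\nu_\tau:=F^*\delta_0$$
counts its zeros with multiplicity.

Choose $R(\lambda)=A(1+|\lambda|)>\max(1,|\lambda|)$ such that $|P_\lambda(z)|\ge2|z|$ for $|z|\ge R(\lambda)$. Then
\begin{equation}\label{eq:escape}
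|z_{i,k}|\ge R(\lambda)\text{ for some }k<m_i\ \Longrightarrow\ |z_{i,m_i}|\ge2|z_{i,n_i}|\text{ and }|F_i|>1~.
\end{equation}
So $|F_i|\le1$ implies $|z_{i,k}|\le R(\lambda)+1$ for all $k\le m_i$. Taking $k=1$ and using (F1), we see that $\{|F|\le1\}$ is bounded independently of $\tau$.

We fix a large ball $\B\supset\cC_d$ depending only on $d$, whose size is specified in the proof of Lemma~\ref{lm:curve}, and we put $R:=2\sup_\B R(\lambda)$. On $\B$ we have $d^{m_i}g_i=\log^+|z_{i,m_i}|+O(1)$. For $0<\eta\le1/e$, it follows from~\eqref{eq:escape} that
\begin{equation}\label{eq:u}
u_i:=\log\max(|F_i|,\eta)-d^{m_i}g_i\quad\text{satisfies}\quad|u_i|\le A\log(1/\eta)\text{ on }\B~.
\end{equation}

We shall use B\'ezout's theorem in the following form, obtained by counting poles at infinity.
\begin{itemize}
\item[(B)] Let $\Gamma\subset\C^N$ be an algebraic curve. A polynomial which is $O(|\lambda|^k)$ at infinity on $\Gamma$, and has finitely many zeros on $\Gamma$, has at most $k\deg\Gamma$ zeros there. They are counted with multiplicity on the normalization.
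\end{itemize}

\subsection{The pressure.}
For $\lambda\in\cC_d$, $P=P_\lambda$ and $t>0$, set
$$Z_l(\lambda,t):=\sum_{P^l(y)=2R}|(P^l)'(y)|^{-t}~,\qquad\pr(\lambda,t):=\limsup_{l\to\infty}\frac1l\log Z_l(\lambda,t)~.$$
By Koebe's theorem, replacing $2R$ by another escaping point does not change $\pr$. Moreover, uniformly on $\cC_d$,
\begin{equation}\label{eq:Zint}
Z_l(\lambda,t)\asymp\int_{R<|P^l|<2R}|(P^l)'|^{2-t}~,
\end{equation}
where the integral is with respect to area.

Let $f$ be a Riemann map of the basin of infinity with $f(z^d)=P(f(z))$. At the $d^l$ equally spaced solutions of $f(z^{d^l})=2R$ we have $|f'(z)|\asymp d^l|(P^l)'(f(z))|^{-1}$. Hence $I_f(|z|)\asymp d^{l(t-1)}Z_l$, which gives the classical formula
\begin{equation}\label{eq:beta}
\beta_f(t)=t-1+\pr(\lambda,t)/\log d~.
\end{equation}

Przytycki, Rivera-Letelier and Smirnov~\cite{PRS} proved that $\pr(\lambda,t)$ is the supremum of the topological pressures of $-t\log|P'|$ on compact invariant uniformly expanding sets. Such sets persist under perturbation, so $\pr(\cdot,t)$ is \emph{lower semicontinuous}. We define
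$$\pr_d(t):=\sup_{\lambda\in\cS}\pr(\lambda,t)~.$$

\begin{lemma}\label{lm:trivial}
One has $\pr(\lambda,t)\le\max(1-t/2,0)\log d$ on $\cC_d$, and $\pr_d(t)\ge0$.
\end{lemma}

\begin{proof}
The integral in~\eqref{eq:Zint} is $O(d^l)$ for $t=0$ and $O(1)$ for $t=2$. The first claim follows from H\"older's inequality if $t\le2$, and from $Z_l(\lambda,t)\le Z_l(\lambda,2)^{t/2}$ if $t\ge2$.

In the family $z^d/d+a^d$, a parameter with a parabolic fixed point is a limit of Misiurewicz parameters, so it lies in $\cS$. Some backward orbit of $2R$ converges to the parabolic point. The derivatives along this orbit are subexponential, so the pressure is nonnegative.
\end{proof}

\section{Effective Thurston rigidity.}\label{sec:rigid}

This section is devoted to the following inequality and to two of its consequences.

\begin{theorem}\label{tm:loj}
There is a constant $A_0$ depending only on $d$ with the following property. Let $\tau$ be a type, $M=|\tau|$, $\lambda\in\C^N$, $0<\rho\le\frac12$ and $K,Q\ge1$. Assume that
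\begin{enumerate}
\item $z_{i,k}(\lambda)$ is within distance $\rho$ of a critical point for at most $K$ pairs $(i,k)$ with $0\le k<m_i$;
\item each disk of radius $\rho$ contains $z_{i,k}(\lambda)$ for at most $Q$ pairs $(i,k)$ with $n_i\le k<m_i$.
\end{enumerate}
Put $\kappa:=(2^KQ)^{A_0}$. If $|F(\lambda)|\le\rho^{\kappa M^3}$, then $\dist(\lambda,F^{-1}(0))\le|F(\lambda)|^{1/\kappa}$.
\end{theorem}

\subsection{Approximate portraits.}
A \emph{portrait} is a finite set $X$ with a map $f:X\to X$ and marked elements $x_0,\ldots,x_{d-2}$, not necessarily distinct. For $(z,b)\in\C^X\times\C$, put
$$P_{z,b}(\zeta):=b+\int_0^\zeta\prod_i(u-z_{x_i})\,du~,\qquad E_x(z,b):=z_{f(x)}-P_{z,b}(z_x)~.$$
The zeros of $E:\C^X\times\C\to\C^X$ realize the portrait. We measure the separation of the points $z_x$ by
$$\Delta(z):=\min_x\prod_{y\neq x}\min(1,|z_x-z_y|)~.$$

\begin{lemma}\label{lm:newton}
Suppose that $\card X\le M$, that $|(z,b)|$ is bounded in terms of $d$, and that $\Delta=\Delta(z)>0$. Put $\Lambda:=(2^M/\Delta)^{A_1}$, where $A_1$ is a large enough constant depending only on $d$. If $\e:=|E(z,b)|\le\Lambda^{-4}$, then $DE(z,b)$ is surjective and $E$ has a zero within distance $\e^{1/2}$ of $(z,b)$.
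\end{lemma}

\begin{proof}
Write $P=P_{z,b}$, and let $V_x$ be the function $(z,b)\mapsto P_{z,b}(z_x)$.

We begin with a way of producing tangent vectors. Let $\dot P$ be a polynomial of degree at most $d-2$. Suppose that near each $z_x$ it has the form $v\circ P-P'\xi$, for some holomorphic germs $v$ and $\xi$. Then $\dot P'/P'=v'\circ P-\xi'-\xi P''/P'$ near $z_x$. Comparing polar parts, we get $\dot P'/P'=-\sum_i\xi(z_{x_i})/(\zeta-z_{x_i})$. So $\dot P$ is the derivative of $P_{z,b}$ along the vector $\mathbf t:=((\xi(z_x))_x,\dot P(0))$, and
\begin{equation}\label{eq:tangent}
dV_x(\mathbf t)=v(P(z_x))\quad\text{for all }x\in X~.
\end{equation}

Now take coefficients with $\sum|\omega_x|=1$, and put $\ell:=\sum\omega_x\,dE_x$. We claim that $\|\ell\|\ge1/\Lambda$. Choose a disk $U$ centered at $0$, depending only on $d$, such that $\frac12U$ contains $P^{-1}(U)$ and all the $z_x$. Set
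$$q(u):=\sum_x\frac{\omega_x}{u-z_{f(x)}}~,\qquad\tilde q(u):=\sum_x\frac{\omega_x}{u-P(z_x)}~,\qquad P_*h(w):=\sum_{P(u)=w}\frac{h(u)}{P'(u)^2}~.$$
Then $\int_U|q-\tilde q|\le A\e^{1/2}$, and $\int_U|P_*h|\le\int_{\frac12U}|h|$ for every $h$.

For generic $w\in U$, we apply~\eqref{eq:tangent} with
$$v(\zeta)=\frac1{w-\zeta}~,\qquad\xi(\zeta)=\sum_{P(u)=w}\frac1{P'(u)^2(u-\zeta)}~.$$
The poles of $v\circ P-P'\xi$ cancel, so this function is indeed a polynomial of degree at most $d-2$. The resulting vector $\mathbf t_w$ satisfies $\ell(\mathbf t_w)=P_*q(w)-\tilde q(w)$. As a function of $w$, $\xi(\zeta)$ is the image of $u\mapsto1/(u-\zeta)$ under $P_*$. Hence $\int_U|\mathbf t_w|\le AM$, and
$$\int_{U\setminus\frac12U}|q|\le\int_U|q|-\int_U|P_*q|\le AM(\|\ell\|+\e^{1/2})~.$$

We apply the mean value inequality and the maximum principle to the polynomial $q(u)\prod_y(u-z_y)$. This bounds every residue of $q$ by $A^M\Delta^{-1}(\|\ell\|+\e^{1/2})$. A bound of the same form then holds for the norm of
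$$\ell':=\sum_x\omega_x\,dV_x=\sum_y\mathrm{Res}_{z_y}(q)\,dz_y-\ell~.$$

Fix $x\in X$. By Hermite interpolation there is a polynomial $\dot P$ of degree at most $d-2$ such that $(\delta_{xy}-\dot P)/P'$ is holomorphic at $z_y$ for every $y$. The points $z_y$ are at mutual distance at least $\Delta$, so the corresponding vector $\mathbf t$ has norm at most $A\Delta^{-A}$. By~\eqref{eq:tangent} we have $\ell'(\mathbf t)=\omega_x$. Summing over $x$ gives $2\le\Lambda(\|\ell\|+\e^{1/2})$ if $A_1$ is large. This proves the claim.

By duality, every vector $y\in\C^X$ has a preimage of norm at most $\Lambda|y|$ under $DE(z,b)$. Start from $p_0=(z,b)$, and let $p_{k+1}-p_k$ be such a preimage of $-E(p_k)$. The second derivative of $E$ is bounded by $A$, and $\Lambda^2\e\le\Lambda^{-2}$ is small. By induction $|E(p_k)|\le2^{-k}\e$. So $p_k$ converges to a zero of $E$, at distance at most $2\Lambda\e\le\e^{1/2}$ from $p_0$.
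\end{proof}

\subsection{Proof of Theorem~\ref{tm:loj}.}
The points $z_{i,k}$ may be too close to each other for Lemma~\ref{lm:newton} to apply. We shall identify some of them, at a well chosen scale.

Write $|F(\lambda)|=e^{-T}$; we may assume $T<\infty$. Let $X$ be the set of pairs $(i,k)$ with $0\le k<m_i$. Put $x_i=(i,0)$, and let $f(i,k)=(i,k+1)$, except that $f(i,m_i-1)=(i,n_i)$. The point $(z,b)=((z_{i,k}(\lambda)),a^d)$ is bounded by \S\ref{sec:basicrel}, and $|E(z,b)|=e^{-T}$.

\smallskip
\noindent\emph{Clusters.}
Put $H:=\log(A_2\rho^{-d})$ with $A_2$ a large constant. Call $s\in[H,T]$ \emph{clear} if no distance $|z_x-z_y|$ lies in $(e^{-s},e^{H-s}]$. Every subinterval of length $M^2H$ contains a clear number. For clear $s$, the condition $|z_x-z_y|\le e^{-s}$ is an equivalence relation. It is compatible with $f$, because it implies $|z_{f(x)}-z_{f(y)}|\le Ae^{-s}+2e^{-T}\le e^{H-s}$.

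Let $W:=64A_1$, and let $n$ be the largest integer with $TW^{-n}\ge2M^2H$. For $0\le l\le n$, pick a clear number $s_l\in[\frac12TW^{l-n},TW^{l-n}]$. Thus $s_0\le2WM^2H$. Let $\sim_l$ be the corresponding relation and $X_l$ the quotient portrait.

Call $x$ \emph{central} if its class for $\sim_0$ contains a point within $\rho/2$ of a critical point. There are at most $K$ central elements. If $x\sim_0y$ are not central, then $|P_\lambda(z_x)-P_\lambda(z_y)|\ge\frac12(\rho/2)^{d-1}|z_x-z_y|$. Since $s_l$ is clear, such a pair satisfies
\begin{equation}\label{eq:inj}
f(x)\sim_lf(y)\ \Longrightarrow\ x\sim_ly~.
\end{equation}

\smallskip
\noindent\emph{Size of the clusters.}
Let $a_l$ be the number of central classes of $X_l$ and $b_l$ its number of cycles. Let $\pi_l$ be the product over $i$ of the eventual periods of $x_i$ in $X_l$. These numbers are nondecreasing in $l$. The sum $h_l:=a_l+b_l+\log_2\pi_l$ satisfies
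$$h_n-h_0\le K+N+N\log_2Q~.$$
We claim that for $l\le J$, every fiber of $X_J\to X_l$ has at most $2^{h_J-h_l}$ elements.

By~\eqref{eq:inj}, $f$ injects the fiber over a noncentral class into the fiber over its image. If the orbit of the class meets a central class, the fiber therefore has at most $1+a_J-a_l$ elements. Otherwise it injects into the set of periodic points lying over one periodic point of $X_l$. These belong to at most $1+b_J-b_l$ cycles, each of which contributes at most $\pi_J/\pi_l$ points. The claim follows in both cases.

\smallskip
\noindent\emph{Choice of the scale.}
Let $J$ maximize $l-2h_l$. Then $n-J\le2(h_n-h_0)$, so
\begin{equation}\label{eq:sJ}
s_J\ge T(2^KQ)^{-A}~.
\end{equation}
Moreover, the fibers of $X_J\to X_l$ have at most $2^{(J-l)/2}$ elements. For $l=J-1$ they are singletons. Pick a representative in each class of $X_J$, and let $z'\in\C^{X_J}$ be the resulting configuration. We fix one class and sort the others according to the last level at which they are equivalent to it. This gives
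$$\log\frac1{\Delta(z')}\le Ms_0+\sum_{l\le J-2}2^{(J-l)/2}s_{l+1}\le Ms_0+\frac{8s_J}W~.$$
With the notation of Lemma~\ref{lm:newton}, we get $4\log\Lambda\le AM^3\log(1/\rho)+s_J/2$. On the other hand $|E(z',b)|\le Ae^{-s_J}$ for the portrait $X_J$. By~\eqref{eq:sJ} and the assumption on $T$, the lemma applies if $A_0$ is large.

We obtain a realization of $X_J$ at distance at most $Ae^{-s_J/2}$ from $(z',b)$. Conjugate it by the translation sending the marked point $x_0$ to $0$, and take a suitable $d$-th root of the constant term. This gives a parameter $\lambda'$ with $|\lambda-\lambda'|\le Ae^{-s_J/(2d)}\le e^{-T/\kappa}$. Since $X_J$ is a quotient of $X$, we have $F(\lambda')=0$.\qed

\subsection{Perturbation and multiplicity of the solutions.}

\begin{corollary}\label{cor:perturb}
Given $\e,\alpha>0$, there is a neighborhood $\Omega$ of $\cS$ such that the following holds for all large $m$. If $\max m_i\le m$, $|w|\le\eta_m:=\exp(-e^{\e m})$ and $\supp\varphi\subset\Omega$, then
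$$|\langle F^*\delta_w-\nu_\tau,\varphi\rangle|\le\|\varphi\|_{C^\alpha}~.$$
\end{corollary}

\begin{proof}
On $\Omega_L$, Theorem~\ref{tm:loj} applies with $\rho=\rho_L$, $K=N^2(1+m/L)$ and $Q=Nm$. Choose $L$ such that $\kappa\le e^{\e m/2}$ for large $m$, and take $\Omega\Subset\Omega_L$. For large $m$, the set $\{|F|<2\eta_m\}\cap\Omega_L$ is covered by $d^{Nm}$ balls of radius $e^{-m^2}$. A component of $\{|F|<2\eta_m\}$ meeting $\Omega$ therefore stays in $\Omega_L$, and has diameter at most $2d^{Nm}e^{-m^2}$. Since $F$ is proper, $F^*\delta_w$ and $F^*\delta_0$ give it the same mass. The total mass is at most $d^{Nm}$, and the estimate follows.
\end{proof}

\begin{corollary}\label{cor:mult}
Given $\e>0$, there are $L$ and $C$ such that $\nu_\tau(\{\lambda\})\le Cd^{\e(|\tau|-|\tau'|)}$ for every zero $\lambda$ of $F$ lying in $\Omega_L\cap\PCF^*(\tau')$.
\end{corollary}

\begin{proof}
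Put $r:=|\tau|-|\tau'|$. Take $\rho$ much smaller than the distances between distinct points of the critical orbits of $P_\lambda$. At all parameters $\lambda'$ near $\lambda$, Theorem~\ref{tm:loj} applies with $K=2N^2+Nr/L$ and $Q=N+r$. It gives $|F(\lambda')|\ge|\lambda'-\lambda|^\kappa$. By the comparison theorem for Lelong numbers~\cite[III.7]{Dem}, the multiplicity of $F$ at $\lambda$ is at most $\kappa^N$. This is at most $Cd^{\e r}$ if $L$ is large.
\end{proof}

\section{Holomorphic disks of parameters.}\label{sec:cover}

In this section we fix $0<\alpha<2$ and $p>\pr_d(\alpha)$. By Lemma~\ref{lm:trivial} we have $p>0$.

\subsection{A covering property.}
Given holomorphic maps $\sigma:2\D\to\C^N$ and $h:2\D\to\C$, we write $h_k(t):=P_{\sigma(t)}^k(h(t))$.

\begin{proposition}\label{prop:cover}
There are $\delta,C>0$ with the following property. Suppose that $\sigma$ stays within distance $\delta$ of some point of $\cS$, and that $|h|<2R$. Then for every $m\ge1$, the disk $\overline\D$ is covered by the closures of finitely many disks $D$ such that $2D\subset2\D$,
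$$\sum r_D^\alpha\le e^{pm}~,$$
and each $D$ is of one of two kinds:
\begin{itemize}
\item \emph{bounded}: $|h_k|\le C$ on $2D$ for all $k\le m$;
\item \emph{escaping}: $|h_k|>R$ on $2D$ for some $k<m$.
\end{itemize}
\end{proposition}

We rely on a lemma about a single polynomial $P=P_\lambda$, $\lambda\in\cS$, with Julia set $J$. For $x\in J$ and small $r$, let $k(x,r)$ be the largest $k$ such that $|P^k|<2R$ on $\overline\D(x,r)$. It is finite, and it tends to infinity uniformly in $x$ as $r\to0$.

\begin{lemma}\label{lm:julia}
Fix $c>0$, and for each $r$ let $J_r$ be a $cr$-separated subset of $J$. Then $\sum_{x\in J_r}r^\alpha e^{-pk(x,r)}\to0$ as $r\to0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Let $k\ge1$, and let $D$ be an open disk with $\overline{2D}\subset2\D$. Call $(D,k)$ \emph{admissible} if $|h_k|<2R$ on $\overline{2D}$, or $|h_k|>R$ on $\overline{2D}$. Its \emph{cost} is $r_D^\alpha e^{-pk}$.

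Suppose first that $\sigma\equiv\lambda\in\cS$ and that $h$ is any holomorphic function. Call a set \emph{null} if it has countable covers by admissible pairs of arbitrarily small total cost. Points are null, and so are countable unions of null sets. Let $t\in\overline\D$. If $h$ is constant or $h(t)\notin J$, a small disk around $t$ is admissible for all large $k$, hence null. If $h'(t)\neq0$, then $h$ is bi-Lipschitz near $t$. We cover $h^{-1}(J)$ near $t$ by small disks of equal radius centered at a maximal separated set, and Lemma~\ref{lm:julia} shows that this part of $h^{-1}(J)$ is null. Only finitely many points remain, so $\overline\D$ is null. By compactness it has a finite admissible cover of cost at most $1$.

Admissibility is an open condition on $(\sigma,h)$, for locally uniform convergence. By Montel's theorem and the compactness of $\cS$, we obtain $\delta>0$ and an integer $k_*$ with the following property. Every $(\sigma,h)$ as in the statement admits a finite admissible cover of $\overline\D$, of cost at most $1$, in which all times are at most $k_*$.

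We now iterate, starting from the pair $(\D,0)$. Suppose that a pair $(D,k)$ satisfies $k<m-k_*$ and $|h_k|<2R$ on $2D$. We apply the previous paragraph to the restriction of $(\sigma,h_k)$ to $2D$, rescaled to $2\D$. This replaces $(D,k)$ by pairs $(D',k')$ covering $\overline D$, with $k<k'\le k+k_*$, and does not increase the total cost. The process stops after finitely many steps. Each remaining disk is then escaping or bounded, and all times are less than $m$. Hence $\sum r_D^\alpha\le e^{pm}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:julia}]
Let $x\in J_r$ and $k=k(x,r)$. On $[r,2r]$ the function $k(x,\cdot)$ is nonincreasing, with values in $\{0,\ldots,k\}$. So it takes the same value $l-1$ at two radii $s$ and $s'=s+r/(k+1)$. There is $y\in\overline\D(x,s)$ with $|P^l(y)|=2R$, and $|P^l|\le A$ on $\D(x,s')$. Cauchy's inequality gives $|(P^l)'(y)|\le A(k+1)/r$.

The inverse branch of $P^l$ at $y$ is univalent on $\D(P^l(y),R)$ and omits $x$. Hence $|(P^l)'(y)|^{-1}\le Ar$. We continue this branch along the circle of radius $2R$. By Koebe's theorem we find $y'\in\D(x,Ar)$ such that $P^l(y')=2R$ and $|(P^l)'(y')|\le A(k+1)/r$. Fix $p'$ with $\pr_d(\alpha)<p'<p$. Since $l\le k+1$ and $p'>0$, we get
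$$r^\alpha e^{-pk}\le Ce^{-p'l}|(P^l)'(y')|^{-\alpha}~.$$
Each $y'$ comes from a bounded number of points $x$, and $l>k(x,2r)$. The sum is thus bounded by a constant times a tail of the convergent series $\sum e^{-p'l}Z_l(\lambda,\alpha)$.
\end{proof}

\begin{corollary}\label{cor:gamma}
For every $t>0$ one has $\sup_{\cC_d}\pr(\cdot,t)=\pr_d(t)$, and therefore $\gamma_d(t)=1-\pr_d(t)/\log d$. In particular $\min(t/2,1)\le\gamma_d(t)\le1$.
\end{corollary}

\begin{proof}
In view of~\eqref{eq:beta} and Lemma~\ref{lm:trivial}, it suffices to prove the first equality for $t=\alpha<2$. Apply the proposition with $\sigma\equiv\lambda\in\cS$ and $h(z)=Rz$. The set $\{R<|P^m|<2R\}$ lies in $\D(0,R)$ and misses the images of the escaping disks. On a bounded disk $|h_m'|\le C/r_D$. By~\eqref{eq:Zint}, we have $Z_m\le Ce^{pm}$ on $\cS$.

For small $s>0$, the function $Z_m(\cdot,\alpha)$ is continuous and psh near $\{G\le s\}$, since it is locally a sum of moduli of holomorphic functions. For large $b$ we have $Z_m\le Ce^{pm}+bG$ on the boundary of $\{G<s\}$, and also on the support of $(dd^cG)^N$. By the domination principle~\cite{BT}, this inequality holds on all of $\{G<s\}$. Thus $Z_m\le Ce^{pm}$ on $\cC_d$, and we let $p$ decrease to $\pr_d(\alpha)$.
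\end{proof}

\subsection{H\"older test functions.}
For $s\ge0$ we fix a smooth partition of unity $(\chi_{s,x})$ on $\C$, indexed by $x\in2^{-s}\Z[i]$. We require that $\supp\chi_{s,x}\subset D_{s,x}:=\D(x,2^{-s})$ and that $\|\chi_{s,x}\|_{C^k}\le A2^{ks}$ for $k\le2$.

\begin{proposition}\label{prop:disk}
Let $\sigma:\D\to\B$ be holomorphic, and let $\psi\in C^\alpha$ be supported in $\frac14\D$. Assume that $\sigma(\supp\psi)$ lies in the $\delta/2$-neighborhood of $\cS$. Then the function $u_j$ of~\eqref{eq:u} satisfies
$$\left|\int\psi\,dd^c(u_j\circ\sigma)\right|\le C\log(1/\eta)\,e^{pm_j}\|\psi\|_{C^\alpha}~,$$
where $C$ does not depend on $\sigma$, $\eta$ or $\tau$.
\end{proposition}

\begin{proof}
Assume $\|\psi\|_{C^\alpha}=1$, and write $u=u_j\circ\sigma$ and $H=\log(1/\eta)$. By Cauchy's inequality there is a fixed $r_0>0$ such that Proposition~\ref{prop:cover} applies, with $h=c_j\circ\sigma$, on every disk of radius $2r_0$ centered in $\supp\psi$. We obtain a cover of the $r_0/2$-neighborhood of $\supp\psi$ by disks with $\sum r_D^\alpha\le Ce^{pm_j}$.

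If $D$ is escaping, $u$ is harmonic on $2D$ by~\eqref{eq:escape}. If $D$ is bounded, $u$ is a difference of two subharmonic functions bounded by $CH$ on $2D$. In both cases $|dd^cu|(\frac32D)\le CH$.

Convolve $\psi$ with an even mollifier at the scales $2^{-s}\le r_0/10$ and take successive differences. Since $\alpha<2$, this gives $\psi=\sum_s\psi_s$ with $\|\psi_s\|_{C^k}\le C2^{(k-\alpha)s}$ for $k\le2$. Each $D_{s,x}$ meeting $\supp\psi_s$ lies in the covered region. Estimating either directly or after an integration by parts, we find
$$\left|\int\chi_{s,x}\psi_s\,dd^cu\right|\le C2^{-\alpha s}\min\big(H,\ |dd^cu|(D_{s,x})\big)~.$$

If $D_{s,x}$ meets a disk $D$ of the cover with $r_D\ge4\cdot2^{-s}$, then $D_{s,x}\subset\frac32D$. For each such $D$, the corresponding terms add up to at most $CH2^{-\alpha s}$. The other disks $D_{s,x}$ are covered by disks with $r_D<4\cdot2^{-s}$. Their number is at most $C4^s\sum r_D^2$, the sum being taken over these small disks. Altogether
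$$\left|\int\psi\,dd^cu\right|\le CH\sum_D\sum_s2^{-\alpha s}\min(1,4^sr_D^2)\le CH\sum_Dr_D^\alpha~.\qedhere$$
\end{proof}

\section{Distribution of the solutions of critical orbit relations.}\label{sec:rel}

We now prove the upper bound when all zeros of $F$ are counted, with their multiplicities.

\begin{theorem}\label{tm:upper}
Let $\alpha>0$ and $0<\gamma<\gamma_d(\alpha)$. For every type $\tau$ one has
$$\|d^{-|\tau|}\nu_\tau-\mu_\bif\|_{-\alpha}\le Cd^{-\gamma m(\tau)}~.$$
\end{theorem}

By Corollary~\ref{cor:gamma} we may decrease $\alpha$ and assume that $\alpha<2$. We choose $p>\pr_d(\alpha)$ and $\e>0$ such that $e^{p+2\e}\le d^{1-\gamma}$. Let $\Omega$ and $\eta_m$ be given by Corollary~\ref{cor:perturb}. We shrink $\Omega$ so that it lies in the $\delta/3$-neighborhood of $\cS$, where $\delta\le1$ comes from Proposition~\ref{prop:cover}. The main step is an estimate on curves.

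\begin{lemma}\label{lm:curve}
Let $m$ be large, $\max m_i\le m$ and $\eta=\eta_m$. Fix $j$, and let $w$ be a regular value of $(F_i)_{i\neq j}$ with $|w|\le1$. Put $\Gamma:=\{F_i=w_i,\ i\neq j\}$ and $\mathsf d:=\prod_{i\neq j}d^{m_i}$. If $\supp\varphi\subset\Omega$ and $\|\varphi\|_{C^\alpha}\le1$, then
$$\left|\int_\Gamma\varphi\,dd^cu_j\right|\le C\,\mathsf d\,m^2e^{(p+\e)m}~.$$
\end{lemma}

For $d=2$ it is understood that $\Gamma=\C$ and $\mathsf d=1$.

\begin{proof}[Proof of Theorem~\ref{tm:upper}]
We may assume that $m(\tau)$ is large. Suppose first that $\supp\varphi\subset\Omega$ and $\|\varphi\|_{C^\alpha}\le1$.

In the setting of the lemma, choose $|w|\le\eta_m$. On $\Gamma$, the measure $dd^c\log\max(|F_j|,\eta_m)$ is the average of $F^*\delta_{(w,w_j)}$ over the circle $|w_j|=\eta_m$. If $m_j\ge m-1$, then Corollary~\ref{cor:perturb} and the lemma give
$$\left|d^{-|\tau|}\langle\nu_\tau,\varphi\rangle-\frac1{\mathsf d}\int_\Gamma\varphi\,dd^cg_j\right|\le Cd^{-\gamma m}~.$$
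The second term does not depend on $(m_j,n_j)$. So $d^{-|\tau|}\langle\nu_\tau,\varphi\rangle$ changes by at most $Cd^{-\gamma m}$ when we modify one pair $(m_j,n_j)$, provided that $m_j$ stays in $\{m-1,m\}$ and all $m_i$ are at most $m$.

Starting from $\tau$, lower a largest $m_i$ by one, and repeat until all $m_i$ equal $m(\tau)$. Then raise the $m_i$ by one in turn, indefinitely. At each step set the corresponding $n_i$ to $0$. Every level $m>m(\tau)$ is used at most $2N$ times, so the total change is at most $Cd^{-\gamma m(\tau)}$.

The limit along this sequence of types is $\langle\mu_\bif,\varphi\rangle$. Indeed, suppose that all $m_i$ equal $m$. By Corollary~\ref{cor:perturb}, we may replace $d^{-|\tau|}\nu_\tau$ by $\bigwedge_id^{-m}dd^c\log\max(|F_i|,\eta_m)$. By~\eqref{eq:u}, these potentials converge uniformly to the $g_i$ on $\B$.

This proves the estimate for functions supported in $\Omega$. Now let $0\le\chi\le1$ be smooth, supported in $\Omega$ and equal to $1$ on $\cS$. Both measures have mass one, so $d^{-|\tau|}\langle\nu_\tau,1-\chi\rangle\le Cd^{-\gamma m(\tau)}$. The general case follows by writing $\varphi=\chi\varphi+(1-\chi)\varphi$.
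\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:curve}]
The curve $\Gamma$ is smooth, of degree at most $\mathsf d$. The measure $|dd^cu_j|$ on $\Gamma$ has mass at most $2\mathsf d\,d^m$. We may thus mollify $\varphi$ at scale $d^{-m/\alpha}$, at the cost of an error $C\mathsf d$. From now on $\|\varphi\|_{C^2}\le e^{Cm}$, and $\supp\varphi$ lies within $\delta/2$ of $\cS$.

\smallskip
\noindent\emph{A projection with few ramification points.}
By (F1), the set $\{P_\lambda(c_i)=0,\ i\neq j\}$ is a finite union of lines. Fix a small closed ball of linear forms, none of which vanishes identically on one of these lines. On $\Gamma$ we have $|z_{i,k}|\le R(\lambda)+1$ for $i\neq j$ and $k\le m_i$. By homogeneity, every form $\ell$ in the ball satisfies $|\lambda|\le A(1+|\ell(\lambda)|)$ on $\Gamma$. Hence $\ell:\Gamma\to\C$ is proper, of degree at most $\mathsf d$. The ball $\B$ is chosen so large that it contains all points of $\Gamma$ whose image is within distance $8$ of $\ell(\supp\varphi)$.

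The ramification divisor of $\ell|_\Gamma$ is the zero divisor of the Jacobian of $((F_i)_{i\neq j},\ell)$. By the chain rule and the bound on the $z_{i,k}$, this Jacobian is $O(|\lambda|^{Am})$ on $\Gamma$. By (B), there are at most $Am\mathsf d$ ramification points, counted with multiplicity.

Choose an integer $S\le Cm$ such that $2^S\ge1+\|\varphi\|_{C^2}^2$. Let $|d\ell|$ be the norm of $\ell$ on the tangent line of $\Gamma$. At each point, the proportion of forms with $|d\ell|^2\le2^{-S}$ is at most $A2^{-S}$. The area of $\Gamma\cap\B$ is at most $A\mathsf d$. By Fubini's theorem we can fix $\ell$ such that
\begin{equation}\label{eq:generic}
\mathrm{Area}\big(\Gamma\cap\B\cap\{|d\ell|^2\le2^{-S}\}\big)\le A2^{-S}\mathsf d~.
\end{equation}

\smallskip
\noindent\emph{A partition of unity on $\Gamma$.}
A \emph{piece} of level $s$ is a component $V$ of $\Gamma\cap\ell^{-1}(4D_{s,x})$. It is \emph{good} if $\ell$ is injective on it, and \emph{bad} otherwise. Let $\chi_V$ be equal to $\chi_{s,x}\circ\ell$ on $V$ and to $0$ elsewhere. By the Riemann--Hurwitz formula, a bad piece of degree $k$ contains at least $k-1\ge k/2$ ramification points. So the bad pieces of any given level have total degree at most $Am\mathsf d$.

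Let $\theta_s$ be the sum of the $\chi_V$ over the bad pieces of level $s$. Put $\Theta_s:=\theta_0\cdots\theta_s$ and $\Theta_{-1}:=1$. Locally $\Theta_s$ is a function of $\ell$, whose derivatives of order $k\le2$ are at most $A2^{ks}$. We have
$$1=\Theta_S+\sum_{s=0}^S\ \sum_{V\text{ good of level }s}\Theta_{s-1}\chi_V~.$$

For $s=0$, at most $A\mathsf d$ terms meet $\supp\varphi$. For $s\ge1$, a nonzero term forces $V$ to lie in a bad piece of level $s-1$, so there are at most $Am\mathsf d$ such terms. Parameterize a good piece by the map $\sigma:\D\to V$ obtained by inverting $\ell$ and rescaling. The function $(\Theta_{s-1}\chi_V\varphi)\circ\sigma$ is supported in $\frac14\D$ and has bounded $C^\alpha$ norm. By Proposition~\ref{prop:disk}, the good pieces contribute at most $C\mathsf d\,m^2e^{(p+\e)m}$ in total.

It remains to consider $\Theta_S\varphi$. On its support $Y$ we have $\int_Y|d\ell|^2\le A4^{-S}m\mathsf d$. Together with~\eqref{eq:generic}, this gives $\mathrm{Area}(Y)\le A2^{-S}m\mathsf d$. Integrating by parts and using~\eqref{eq:u}, we obtain
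$$\left|\int_\Gamma\Theta_S\varphi\,dd^cu_j\right|\le Ce^{\e m}\int_Y\left(4^S|d\ell|^2+1+\|\varphi\|_{C^2}^2\right)\le Ce^{\e m}m\mathsf d~.\qedhere$$
\end{proof}

\section{Exact periods and preperiods.}\label{sec:exact}

We now pass from $\nu_\tau$ to $\mu_\tau$. Let $\mu(\cdot)$ denote the M\"obius function. For $n\ge0$ and $q\ge1$, consider the following formal combinations of pairs $[m',n']$:
\begin{align*}
\Pi(0,q)&:=\sum_{r|q}\mu(q/r)\,[r,0]~,\\
\Pi(n,q)&:=\sum_{r|q}\mu(q/r)\big([n+r,n]-[n-1+r,n-1]-\mathbf 1_{q|n-1}[r,0]\big)\quad(n\ge1)~.
\end{align*}
Let $\mathsf N(n,q)$ be the number obtained by replacing each $[m',n']$ by $d^{m'}$, and put $\mathsf N_\tau:=\prod_i\mathsf N(n_i,m_i-n_i)$. For $n\ge1$ we have $\mathsf N(n,q)=(d^n-d^{n-1}-\mathbf 1_{q|n-1})\,\mathsf N(0,q)$. Hence $\mathsf N_\tau\ge d^{|\tau|}/A$, except in the excluded case $d=2$, $n_0=1$.

\begin{theorem}\label{tm:exact}
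Let $\alpha>0$ and $0<\gamma<\gamma_d(\alpha)$. For every type $\tau$ one has
$$\Big\|\sum_{\lambda\in\PCF^*(\tau)}\delta_\lambda-\mathsf N_\tau\,\mu_\bif\Big\|_{-\alpha}\le Cd^{|\tau|-\gamma m(\tau)}~.$$
Consequently $\card\PCF^*(\tau)=\mathsf N_\tau(1+O(d^{-\gamma m(\tau)}))$, and $\|\mu_\tau-\mu_\bif\|_{-\alpha}\le Cd^{-\gamma m(\tau)}$ for large $m(\tau)$.
\end{theorem}

Call a postcritically finite parameter \emph{regular} if $a\neq0$ and $z_{i,k}\neq c_j$ for all $i\neq j$ and $k\ge0$. We rely on the next two lemmas.

\begin{lemma}\label{lm:regular}
Let $\lambda$ be regular, and let $k_i$ and $q_i$ be the exact preperiod and period of $c_i$. There are local coordinates $(x_i)$ centered at $\lambda$ with the following property. If $m>n\ge k_i$ and $q_i$ divides $m-n$, then $z_{i,m}-z_{i,n}$ is a unit times $x_i$ when $k_i\ge1$, and a unit times $x_i^{1+\lceil n/q_i\rceil}$ when $k_i=0$.

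When $k_i\ge1$ one can take $x_i=z_{i,k_i}-y_i$, where $y_i$ is a repelling periodic point depending holomorphically on the parameter.
\end{lemma}

\begin{lemma}\label{lm:irregular}
The parameters that are not regular have $\nu_\tau$-mass at most $Cd^{|\tau|-\gamma m(\tau)}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{tm:exact}]
Expand the product of the $\Pi(n_i,m_i-n_i)$ as a combination of types $\sum\epsilon_{\tau'}\tau'$, and set $\nu^*:=\sum\epsilon_{\tau'}\nu_{\tau'}$.

At a regular parameter, the mass of $\nu_{\tau'}$ is the product of the orders of vanishing given by Lemma~\ref{lm:regular}, the order being $0$ when a relation fails. We have $\lceil n/q_i\rceil-\lceil(n-1)/q_i\rceil=\mathbf 1_{q_i|n-1}$. By M\"obius inversion, the order attached to $\Pi(n,q)$ is therefore $1$ if $(n,q)=(k_i,q_i)$, and $0$ otherwise. So $\nu^*$ agrees with the counting measure of $\PCF^*(\tau)$ on regular parameters.

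This counting measure is at most $\nu_\tau$. By Lemma~\ref{lm:irregular} and Theorem~\ref{tm:upper}, the norm in the statement is at most
$$C\sum_{\tau'}|\epsilon_{\tau'}|\sum_jd^{|\tau'|-\gamma m_j'}~.$$
In $\Pi(n_i,m_i-n_i)$, each value $m_i'\le m_i$ occurs at most three times. Since $\gamma<1$, summing the geometric series gives the bound. The two consequences follow by testing on the constant function.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:regular}]
If $k_i\ge1$, the cycle reached by $c_i$ contains no critical point, so it is repelling. The map $P^{m-k_i}-P^{n-k_i}$ has a simple zero at $y_i$, which gives the assertion on $z_{i,m}-z_{i,n}$.

If $k_i=0$, put $x_i:=z_{i,q_i}-c_i$. The critical point $c_i$ is simple and is the only one in its cycle. Thus $z_{i,lq_i}-c_i=x_i+O(x_i^2)$ for $l\ge1$. With $q=m-n$, we write
$$z_{i,m}-z_{i,n}=(z_{i,q}-c_i)\prod_{k=0}^{n-1}\frac{P(z_{i,k+q})-P(z_{i,k})}{z_{i,k+q}-z_{i,k}}~.$$
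The $k$-th factor is a unit times $x_i$ if $q_i$ divides $k$, and a unit otherwise.

It remains to show that the $dx_i$ are independent. Let $\dot\lambda$ be annihilated by all of them. We claim that $dz_{i,k}(\dot\lambda)$ depends only on the point $z_{i,k}(\lambda)$. This is clear if $c_i$ is periodic, because its cycle meets no other critical orbit. If $c_i$ is not periodic and $k\ge1$, it is the velocity of the holomorphic continuation of $z_{i,k}(\lambda)$ as a preperiodic point. Finally, a nonperiodic critical point occurs only once among the $z_{i,k}$. This proves the claim.

We thus get a vector in the kernel of $DE$, for the portrait formed by the critical orbits of $P_\lambda$. By Lemma~\ref{lm:newton} with $\e=0$, this kernel is a line. It is spanned by the infinitesimal conjugacy by a translation. Since $c_0\equiv0$, our vector vanishes, and since $a\neq0$ we get $\dot\lambda=0$.
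\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:irregular}]
Take $0<\e<1-\gamma$, and let $L$ be given by Corollary~\ref{cor:mult}. The mass outside $\Omega_L$ is controlled by Theorem~\ref{tm:upper}, applied to a cutoff function. At a nonregular zero in $\Omega_L$, the orbit of some $c_i$ contains some $c_j$ with $j\neq i$.

Fix $i$, $j$ and the exact type $\tau'$ of such a zero, with preperiods $k_l$ and periods $q_l$. Then $q_i=q_j$, $k_i\ge k_j$, and
$$z_{i,k_i-k_j}=z_{j,r}\quad\text{for some }0\le r<q_j~.$$
Consider this equation on the curve defined by the relations of $\tau'$ with index $l\neq i$. Its solutions lie in $\cC_d$, so there are finitely many. On the curve $z_{j,r}=O(|\lambda|)$ by~\eqref{eq:escape}. By (B), the number of solutions is at most
$$d^{k_i-k_j}\prod_{l\neq i}d^{m_l'}=\prod_{l\neq j}d^{m_l'}~.$$

We multiply by the bound of Corollary~\ref{cor:mult}, and we sum over $r$, over $k_l\le n_l$ and over $q_l\le m_l-n_l$. For $l\neq j$ the sums are geometric. For $l=j$ there are at most $m_j^3$ terms. The total mass is at most $C\sum_jm_j^3d^{|\tau|-(1-\e)m_j}$, which proves the lemma.
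\end{proof}

\section{Optimality of the exponent.}\label{sec:opt}

\subsection{Proof of Theorem~\ref{main}.}
The upper bound is Theorem~\ref{tm:exact}. For the lower bound, we apply the next result to an index $j$ with $m_j=m(\tau)$.

\begin{theorem}\label{tm:lower}
Let $\alpha>0$ and $\gamma>\gamma_d(\alpha)$. For all large $m$, all $0\le n<m$ and all $j$, every probability measure $\nu$ supported on $\{z_{j,m}=z_{j,n}\}$ satisfies $\|\nu-\mu_\bif\|_{-\alpha}\ge d^{-\gamma m}$.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:gamma} we can choose $p$ with $(1-\gamma)\log d<p<\pr_d(\alpha)$. Theorem~\ref{tm:exact} and Lemma~\ref{lm:irregular} show that regular Misiurewicz parameters are dense in $\cS$. By lower semicontinuity, one of them, $\lambda_1$, satisfies $\pr(\lambda_1,\alpha)>p$. Write $P=P_{\lambda_1}$. Its filled Julia set is equal to its Julia set $J$.

\smallskip
\noindent\emph{A system of inverse branches.}
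Let $D$ be a disk centered at a point $w_0\in J$, such that $3D$ misses the postcritical set. All inverse branches of $P^l$ are defined on $3D$, and the diameters of their images of $2D$ tend to $0$ uniformly as $l\to\infty$. The postcritical set is finite, so Koebe's theorem allows us to compute the pressure with base point $w_0$.

Choose $l_0$ with $P^{l_0}(\frac12D)\supset J$. Each branch of $P^{-l}$ can be prolonged to a branch of $P^{-l-l_0}$ sending $w_0$ into $\frac12D$. Its derivative decreases by at most a constant factor. For a suitable large $L$ we thus get branches $\phi_1,\phi_2,\ldots$ of $P^{-L}$, mapping $\overline D$ into $D$ with disjoint images, and numbers $\rho_k\in(0,1)$ such that
$$|\phi_k'|>\rho_k\text{ on }\overline D~,\qquad\sum_k\rho_k^\alpha\ge e^{pL}~.$$

We use the notation and the coordinates of Lemma~\ref{lm:regular} at $\lambda_1$, and write $x'=(x_i)_{i\neq j}$. Let $\psi$ be the branch of $P^{-q_j}$ fixing $y_j$. It contracts a small disk $D_0$ around $y_j$. For $L$ consecutive large values of $l$, fix a branch $\iota_l$ of $P^{-l}$ mapping $\overline D$ into $D_0$. These finitely many branches persist, with the same properties, on a small polydisk $U=U'\times U''$ in the coordinates $(x',x_j)$.

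\smallskip
\noindent\emph{The test function.}
Put $s=\lfloor\sqrt m\rfloor$, and write $m=k_j+sq_j+l+rL$ with $l$ one of the chosen values. For a word $\omega$ of length $r$, let $\phi_\omega$ be the corresponding composition of the $\phi_k$, and $\rho_\omega$ the product of the $\rho_k$. Consider the equation
$$z_{j,k_j}(\lambda)=\psi_\lambda^s\circ\iota_{l,\lambda}\circ\phi_{\omega,\lambda}(w)~,\qquad\lambda\in U,\ w\in D~.$$
It says that $x_j$ equals a holomorphic function of $(\lambda,w)$, which tends to $0$ uniformly as $m\to\infty$. By Rouch\'e's theorem it has a unique solution $\lambda=\Xi_\omega(x',w)$ with given $x'$ and $w$.

The map $\Xi_\omega$ is a biholomorphism from $U'\times D$ onto an open set $\cT_\omega$, with inverse $(x',z_{j,m})$. It converges to $(x',w)\mapsto(x',0)$, uniformly in $\omega$. The sets $\cT_\omega$ are pairwise disjoint.

On $\cT_\omega$ we have $|(P_\lambda^{m-k})'(z_{j,k})|\le C^s/\rho_\omega$ for all $k\le m$. The chain rule gives $|dz_{j,m}|\le1/r_\omega$, where $r_\omega:=C^{-\sqrt m}\rho_\omega$ for a larger constant $C$. Fix a smooth function $\chi\ge0$ with compact support in $U'\times D$, such that $\chi(0,w_0)>0$. Define
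$$\varphi:=\sum_\omega r_\omega^\alpha\,\mathbf 1_{\cT_\omega}\,\chi(x',z_{j,m})\,|z_{j,m}-z_{j,n}|^2~.$$

By the bound on $dz_{j,m}$, the set $\cT_\omega$ contains the ball of radius $r_\omega/C$ around each point of $\Xi_\omega(\supp\chi)$. The functions $z_{j,m}$ and $z_{j,n}$ are bounded on $\cT_\omega$. By Cauchy's inequalities, the derivatives of order $k$ of the term indexed by $\omega$ are $O(r_\omega^{\alpha-k})$. The supports are disjoint, so $\|\varphi\|_{C^\alpha}\le C$. Clearly $\langle\nu,\varphi\rangle=0$.

\smallskip
\noindent\emph{Its integral.}
Since $d^mg_j=g_\lambda(z_{j,m})$, we have $\langle\mu_\bif,\varphi\rangle=d^{-m}\sum r_\omega^\alpha I_\omega$, where
$$I_\omega:=\int_{U'\times D}\chi\,|w-z_{j,n}\circ\Xi_\omega|^2\ dd^c\big(g_{\Xi_\omega}(w)\big)\wedge\bigwedge_{i\neq j}dd^c(g_i\circ\Xi_\omega)~.$$
We claim that $I_\omega\ge1/C$ for large $m$, uniformly in $n$ and $\omega$.

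If not, $I_\omega\to0$ along a sequence with $m\to\infty$, and we may assume that $z_{j,n}\circ\Xi_\omega$ converges to a holomorphic function $\zeta$. The potentials converge uniformly. The limit measure is the integral of the equilibrium measures of $P_{(x',0)}$ against $\bigwedge_{i\neq j}dd^cg_i(x',0)$. By (F3), applied to the family $\{x_j=0\}$, its support contains $\{0\}\times(J\cap D)$. Hence $\zeta(0,w)=w$ for $w\in J$ near $w_0$, and therefore on all of $D$.

If $m-n$ equals a constant $q$ along a subsequence, we get $P^q(w)=w$ on $D$, which is absurd. If $m-n\to\infty$, then $g_\lambda(z_{j,n})=d^{n-m}g_\lambda(z_{j,m})\to0$. So $g_{\lambda_1}$ vanishes on $D$, which is also absurd. This proves the claim.

Since $rL=m-O(\sqrt m)$, we conclude that $\langle\mu_\bif,\varphi\rangle\ge C^{-\sqrt m}d^{-m}e^{pm}$. The theorem follows from the choice of $p$.
\end{proof}

\subsection{Proof of Theorem~\ref{main2}.}
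Corollary~\ref{cor:gamma} gives $\gamma_d(\alpha)=1$ for $\alpha\ge2$. Clearly $B_d\le B$. We fix $t>0$ and a univalent map $f(z)=z+O(1)$ on $\{|z|>1\}$, and we show that $\sup_dB_d(t)\ge\beta_f(t)$.

We may assume that $f$ omits a disk. Indeed, the growth rate of $I_f$ is already attained on one of two half circles. Remove from $\{|z|>1\}$ a small closed disk centered at the midpoint of the other half, and precompose $f$ with the Riemann map of the remaining domain. This map extends conformally across the preimage of the first half circle. By Koebe's theorem, $\beta_f(t)$ does not decrease. After an affine normalization, $f$ omits a disk $\D(0,\delta)$.

Let $\Phi_d$ be the $d$-th Faber polynomial of $f$. One has $\Phi_d(f(z))=z^d+d\sum_{k\ge1}b_{dk}z^{-k}$, and the Grunsky inequality gives $\sum_kk|b_{dk}|^2\le1/d$, see~\cite[Chapter~3]{P}. For large $d$, the polynomial $P:=\Phi_d/d^2$ therefore satisfies
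\begin{equation}\label{eq:faber}
P(f(e^{s/d}))=d^{-2}\big(e^s+h(s)\big)~,\qquad|h(s)|\le d\ \text{ for }\ \mathrm{Re}\,s\ge1~.
\end{equation}
By the maximum principle, $|P|\le2/d$ inside the curve $f(\{|z|=e^{1/d}\})$. So $P$ maps $\D(0,\delta)$ into itself. If $|P(y)|\ge\delta$, then $y=f(e^{s/d})$ with $|e^s|\ge\delta d^2-d$. Since $|h'(s)|\le d$ there, $y$ is not critical. All critical values thus lie in $\D(0,\delta)$, and the Julia set of $P$ is connected.

Fix $R_0>\sup_{1<|z|<2}|f|$, and let $\delta\le|w|\le R_0$. By Rouch\'e's theorem, the preimages of $w$ are the points $f(z_k)$, where
$$d\log z_k=\log(d^2w)+2\pi ik+O(1/d)~,\qquad0\le k<d~.$$
They lie in $\{\delta\le|y|<R_0\}$; in particular $R_0$ escapes. Differentiating~\eqref{eq:faber} gives $|P'(f(z_k))|\asymp d/|f'(z_k)|$. With $r_d:=d^{2/d}$, Koebe's theorem yields
$$\sum_{P(y)=w}|P'(y)|^{-t}\asymp d^{1-t}I_f(r_d)~,$$
uniformly in $w$ and $d$. We iterate this estimate and use~\eqref{eq:beta}, which gives
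$$B_d(t)\ge\frac{\log I_f(r_d)-O(1)}{\log d}~.$$
Since $r_d-1\sim2d^{-1}\log d$, the upper limit of the right hand side is $\beta_f(t)$. Hence $\sup_dB_d=B$.

Finally, $B$ is convex, with $B(0)=0$ and $B(2)=1$, and $B(1)\le0.46$ by~\cite{HS}. So $B(\alpha)<\alpha/2$ for $0<\alpha<2$, and the last assertions follow.\qed

\end{document}
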